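\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, enumerate}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\SW{\operatorname{SW}}
\def\s{\mathfrak{s}}
\def\del{\partial}
\def\tS{\widetilde{\Sigma}}
\def\hS{\widehat{\Sigma}}

\begin{document}

\title{Neck cutting and the Thom conjecture for connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu and Neithalath proved that skein lasagna modules are multiplicative under connected sums, by cutting surfaces along the neck. We seek similar behavior for genus bounds from Seiberg-Witten theory, whose invariants vanish on connected sums. We obtain an adjunction inequality for the connected sum of any number of Lefschetz fibrations with base and fiber of positive genus, and show that connected sums of symplectic multisections minimize genus. A similar result holds for sums of copies of one symplectic manifold with $b_1>0$. As an application, we find infinitely many smooth structures on connected sums with arbitrarily many summands of $b^+>1$.
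\end{abstract}

\maketitle

\section{Introduction}
One of the main achievements of gauge theory is the solution of the Thom conjecture \cite{KM} and of its symplectic version \cite{MST, OSThom}: a connected symplectic surface has the smallest genus in its homology class. The proofs rest on the non-vanishing of the Seiberg-Witten invariants, and they stop working as soon as we take the connected sum of two manifolds with $b^+>0$. This leaves a basic problem. Given symplectic surfaces $S_i\subset X_i$, does $S_1\#\cdots\#S_n$ minimize genus in $X_1\#\cdots\#X_n$? The answer is no for $\CP^2\#\CP^2$ \cite{MMRS}. For other summands, the known adjunction inequalities come from the stable cohomotopy invariant of Bauer and Furuta \cite{BF}; see \cite{FKMM}, and \cite{IS, BI} for summands with $b_1>0$. These results need congruence conditions on the summands, and allow at most four of them, because that invariant also vanishes for longer sums \cite{Bauer}.

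The skein lasagna modules of Morrison, Walker, and Wedrich \cite{MWW} behave differently. Manolescu and Neithalath \cite{MN} showed that, over a field, the module of a connected sum is the tensor product of the modules of the summands. Ren and Willis \cite{RW} extracted genus bounds from this theory, and these do survive connected sums. However, the closed manifolds for which they obtain such bounds are negative definite. Our goal is to find similar bounds for symplectic manifolds, with the Seiberg-Witten invariants in place of link homology.

We will deal with the following class of summands.

\begin{definition}\label{def:adm}
A closed, connected symplectic $4$-manifold $X$ is \emph{admissible} if it is equipped with
\begin{itemize}
\item a connected symplectic surface $F\subset X$ of positive genus, with $F\cdot F\geq 0$; and
\item a non-zero class $\phi\in H^1(X;\Z)$ whose restriction to $F$ is zero.
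\end{itemize}
We say that $\alpha\in H_2(X;\Z)$ \emph{winds} if $\langle\phi\cup\psi,\alpha\rangle\neq0$ for some $\psi\in H^1(X;\Z)$.
\end{definition}

Let $K_X$ denote the canonical class of $X$. We prove the following.

\begin{theorem}\label{thm:main}
Let $X_1,\dots,X_n$ be admissible, and let $\Sigma\subset X_1\#\cdots\#X_n$ be a closed, connected surface in the class $(\alpha_1,\dots,\alpha_n)$. If $m$ of the classes $\alpha_i$ wind, then
$$2g(\Sigma)\ \geq\ 2m+\sum_{i=1}^n\bigl(\alpha_i\cdot\alpha_i+|K_{X_i}\cdot\alpha_i|\bigr).$$
\end{theorem}

There is no bound on $n$, no congruence condition, and no assumption on the signs of the self-intersections. The term $2m$ makes the inequality sharp. Indeed, a connected symplectic surface $S$ has $2g(S)=2+S\cdot S+K\cdot S$, so we get the Thom conjecture for these sums:

\begin{corollary}\label{cor:thom}
Let $S_i\subset X_i$ be connected symplectic surfaces in admissible manifolds, and suppose that each class $[S_i]$ winds. Then every connected surface homologous to $S_1\#\cdots\#S_n$ in $X_1\#\cdots\#X_n$ has genus at least $g(S_1)+\dots+g(S_n)$.
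\end{corollary}

Examples of admissible manifolds include:
\begin{itemize}
\item Lefschetz fibrations and surface bundles whose base and fiber have positive genus, with a symplectic form that makes the fibers symplectic;
\item K\"ahler surfaces that fiber over a curve of positive genus, with general fiber of positive genus; for instance $T^2\times T^2$, Kodaira fibrations, and K\"ahler elliptic surfaces over irrational curves;
\item The blow-ups of these manifolds.
\end{itemize}
In these cases $F$ is a fiber, and we can pull back $\phi$ and $\psi$ from the base. It follows that every class $\alpha$ with $\alpha\cdot F\neq0$ winds. Thus, Corollary~\ref{cor:thom} applies to all connected symplectic multisections.

Taking $\Sigma$ to be a sphere in Theorem~\ref{thm:main}, we also see that these sums never dissolve.

\begin{corollary}
A connected sum of admissible manifolds contains no embedded sphere of positive self-intersection. In particular, it has no $\CP^2$ or $S^2\times S^2$ summand.
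\end{corollary}

When all the summands are the same, we can do without the surface $F$.

\begin{theorem}\label{thm:self}
Let $X$ be a closed, connected symplectic $4$-manifold with $b^+(X)>1$. Let $\alpha\in H_2(X;\Z)$ satisfy $\alpha\cdot\alpha>0$, and $\langle\phi\cup\psi,\alpha\rangle\neq0$ for some $\phi,\psi\in H^1(X;\Z)$. Then every connected surface $\Sigma\subset\#^nX$ in the class $(\alpha,\dots,\alpha)$ has
$$2g(\Sigma)\ \geq\ n\bigl(2+\alpha\cdot\alpha+|K_X\cdot\alpha|\bigr).$$
\end{theorem}

By the hard Lefschetz theorem, this applies to any smooth ample curve $S$ in a projective surface $X$ with $b_1>0$ and $b^+>1$. Hence $\#^nS$ minimizes genus in $\#^nX$, for every $n$.

Furthermore, the bounds are strong enough to distinguish smooth structures. Let $X_0$ be the fiber sum of an elliptic K3 surface with $T^2\times T^2$. This is admissible, and has $b^+=5$.

\begin{theorem}\label{thm:exotic}
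For any admissible manifolds $X_1,\dots,X_n$, the topological manifold underlying $X_0\#X_1\#\cdots\#X_n$ has infinitely many smooth structures. In particular, so does $\#^nX_0$ for every $n\geq 1$.
\end{theorem}

Two of our steps have analogues in \cite{MN}. In the proof of their connected sum formula, a surface is cut along the link in which it meets the neck. Each side becomes a surface with an input ball, and the sides can then be handled separately. In the proof of their $2$-handle formula, a surface is arranged to meet the handle in parallel copies of the core, so that all it leaves on the boundary is a cable. Our steps are purely geometric, and use no link homology. After cutting the necks, we replace the parallel cores near $F$ with other caps, in such a way that all the sides lie in a single symplectic manifold. Then we glue the necks back. They are now $1$-handles, which do not destroy the Seiberg-Witten invariants.

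Changing the caps raises the genus by an amount that we cannot control. The new point is that, in an $N$-fold cyclic cover, this has to be done only once for each summand, whereas everything else is multiplied by $N$. Discarding a bounded error in this way is a familiar device in the theory of amenable groups. Finite covers have been used before to sharpen Seiberg-Witten genus bounds \cite{FV, Nagel}, and covers have been used to distinguish smooth structures \cite{DHHRS}. The term $2m$ comes from a higher type adjunction inequality of Ozsv\'ath and Szab\'o \cite{OSHigher}.

Our method needs $b_1>0$ for every summand, so it does not solve the problem stated at the beginning in full.

\begin{question}
Do connected sums of symplectic surfaces minimize genus whenever all the summands have $b^+>1$? Can Theorem~\ref{thm:self} be extended to sums of different manifolds with $b_1>0$?
\end{question}

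\medskip
\textbf{Organization of the paper.} In Section~\ref{sec:skeins} we discuss skeins, and prove an adjunction inequality for surfaces that run through necks. In Section~\ref{sec:covers} we study the lifts of a surface to cyclic covers. We prove Theorem~\ref{thm:main} in Section~\ref{sec:adm}, Theorem~\ref{thm:self} in Section~\ref{sec:self}, and Theorem~\ref{thm:exotic} in Section~\ref{sec:exotic}.

\section{Skeins and necks}\label{sec:skeins}

\subsection{Conventions}
All manifolds and surfaces are smooth and oriented, and surfaces are embedded. Symplectic manifolds carry the symplectic orientation. Replacing the symplectic form $\omega$ with $-\omega$ preserves this orientation and changes the sign of the canonical class. It also preserves admissibility, after we reverse the orientation of $F$.

We will use two results of Gompf \cite[Theorem 1.4 and Lemma 1.6]{Gompf}. First, suppose that two symplectic $4$-manifolds contain connected symplectic surfaces of the same genus and area, with trivial normal bundles. Then their sum along these surfaces has a symplectic form, which agrees with the given forms outside small neighborhoods of the surfaces. The areas can always be matched by rescaling one of the forms. Second, an oriented Lagrangian torus that is non-zero in real homology becomes symplectic, with the given orientation, after an arbitrarily small perturbation of the form.

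\subsection{Cutting the necks}
Let $Z$ be a closed $4$-manifold. Following \cite{MWW, MN, RW}, by a \emph{skein} in $Z$ we mean a compact surface properly embedded in the complement of finitely many disjoint balls. These are the \emph{input balls}, and the skein meets their boundaries in the \emph{input links}. Capping the input links with Seifert surfaces inside the balls gives a closed surface. Its class in $H_2(Z;\Z)$ is the \emph{class of the skein}.

A \emph{junction} is the complement of finitely many disjoint open balls in $S^4$, and its boundary spheres are called \emph{necks}. We write a connected sum as
$$X=X_1\#\cdots\#X_n=P\cup X_1^\circ\cup\dots\cup X_n^\circ,$$
where $P$ is a junction with $n$ necks and $X_i^\circ$ is $X_i$ with a ball removed. A closed surface $\Sigma\subset X$ transverse to the necks is cut into a surface $\Sigma_0\subset P$ and skeins $\Sigma_i\subset X_i^\circ$. The class $\alpha_i$ of $\Sigma_i$ is the $i$th coordinate of $[\Sigma]$. We denote the input link of $\Sigma_i$ by $L_i$, and orient it as $\del\Sigma_i$.

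Conversely, suppose we remove some balls from a connected manifold $Z$, and glue in a collection of junctions along all the resulting boundary spheres. We obtain a closed manifold
\begin{equation}\label{eq:M}
M\cong Z\,\#\,\bigl(\#^r\,S^1\times S^3\bigr)
\end{equation}
for some $r\geq0$. The classes in $H^1(M;\Q)$ dual to the necks span the subspace coming from the copies of $S^1\times S^3$. If a closed surface in $M$ is transverse to the necks, we call its intersections with them the \emph{neck links}.

When $Z$ is symplectic, we set $K=K_Z\in H^2(M;\Z)$. On a connected sum of symplectic manifolds, we set $K=K_{X_1}+\dots+K_{X_n}$. In either case, the \emph{defect} of a closed, possibly disconnected surface is
$$\delta(\Sigma)=-\chi(\Sigma)-\Sigma\cdot\Sigma-K\cdot\Sigma.$$
The defect is additive under disjoint unions, vanishes for symplectic surfaces, and is multiplied by $N$ under $N$-fold covers. Joining two components with a tube increases it by $2$.

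\subsection{Gluing the necks back}
For a closed manifold $M$ with $b^+>1$, the Seiberg-Witten invariant of a $\mathrm{Spin}^c$ structure $\s$ is a linear function $\SW_{M,\s}$ on
$$\mathbb{A}(M)=\Lambda^*H_1(M;\Z)\otimes\Z[U].$$
Suppose that $M$ is as in \eqref{eq:M}, with $Z$ symplectic and $b^+(Z)>1$. Let $\s$ be the extension to $M$ of the canonical $\mathrm{Spin}^c$ structure on $Z$, and let $\sigma_1,\dots,\sigma_r\in H^1(M;\Z)$ be the generators coming from the copies of $S^1\times S^3$. Then
\begin{equation}\label{eq:SW}
\SW_{M,\s}(\gamma_1\cdots\gamma_r)=\pm\det\bigl(\langle\sigma_i,\gamma_j\rangle\bigr)\quad\text{for all }\gamma_1,\dots,\gamma_r\in H_1(M;\Z).
\end{equation}
This combines Taubes' theorem \cite{Taubes}, that the canonical $\mathrm{Spin}^c$ structure has invariant $\pm1$, with the formula for connected sums with $S^1\times S^3$ from \cite[Section 2]{OSHigher}. The moduli space on $M$ is the product of the zero-dimensional moduli space on $Z$ with the torus of flat connections on $\#^rS^1\times S^3$. The classes coming from $H_1(Z)$ vanish on each of these tori.

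We also need the following result.

\begin{theorem}[Ozsv\'ath-Szab\'o {\cite[Section 1]{OSHigher}}]\label{thm:OS}
Let $M$ be a closed, connected $4$-manifold with $b^+>1$. Let $\Sigma\subset M$ be a connected surface of genus $g>0$, representing a non-torsion class with $\Sigma\cdot\Sigma\geq0$. Suppose that $\{A_j,B_j\}$ is a symplectic basis of $H_1(\Sigma;\Z)$ such that $A_1,\dots,A_\ell$ vanish in $H_1(M;\Q)$. Let $b\in\Lambda^dH_1(\Sigma;\Z)$ with $d\leq\ell$, and let $a\in\mathbb{A}(M)$. If $\SW_{M,\s}(a\cdot b)\neq0$, then
$$|\langle c_1(\s),[\Sigma]\rangle|+\Sigma\cdot\Sigma+2d\ \leq\ 2g-2.$$
\end{theorem}

\begin{proposition}\label{prop:necks}
Let $Z$ be a closed, connected symplectic $4$-manifold with $b^+>1$, and let $M$ be obtained from $Z$ by gluing in junctions. Let $\hS\subset M$ be a closed surface transverse to the necks, with $c$ components and with $\hS\cdot\hS>0$. If the neck links span a subspace of dimension $k$ in $H_1(\hS;\Q)$, then
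$$\delta(\hS)\ \geq\ 2k-2(c-1).$$
\end{proposition}

\begin{proof}
Join the components of $\hS$ with $c-1$ tubes. This increases the defect by $2(c-1)$ and does not change $H_1(\hS)$. A tube that crosses a neck adds a separating circle to the neck link, so the classes of the neck links are also unchanged. Therefore, we can assume that $c=1$.

The genus of $\hS$ is positive. Otherwise we could add a trivial handle, and Theorem~\ref{thm:OS} with $d=0$, together with \eqref{eq:SW}, would give $\hS\cdot\hS\leq0$.

The neck links are disjoint, so their span in $H_1(\hS;\Q)$ is isotropic. Choose a symplectic basis $\{A_j,B_j\}$ of $H_1(\hS;\Z)$ such that $A_1,\dots,A_k$ form a basis for this span. Each neck link lies in a $3$-sphere, and hence $A_1,\dots,A_k$ vanish in $H_1(M;\Q)$.

Up to sign, the intersection number of a curve on $\hS$ with a neck equals its intersection number in $\hS$ with the neck link. A non-zero linear combination of $B_1,\dots,B_k$ pairs non-trivially with one of $A_1,\dots,A_k$. It therefore pairs non-trivially with some neck, and hence with some $\sigma_i$. We deduce that there are classes $\gamma_{k+1},\dots,\gamma_r$ for which the determinant in \eqref{eq:SW} is non-zero on $B_1,\dots,B_k,\gamma_{k+1},\dots,\gamma_r$. Applying Theorem~\ref{thm:OS} with $b=B_1\cdots B_k$ and $d=\ell=k$, we get $\delta(\hS)\geq2k$.
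\end{proof}

\section{Cyclic covers}\label{sec:covers}
In this section $X_1,\dots,X_n$ are closed, connected symplectic $4$-manifolds, each with a primitive class $\phi_i\in H^1(X_i;\Z)$. We do not assume that they are admissible, but we use the word ``winds'' as in Definition~\ref{def:adm}. Fix a closed, connected surface $\Sigma\subset X=X_1\#\cdots\#X_n$ transverse to the necks. We order the summands so that $\alpha_1,\dots,\alpha_m$ are the classes that wind.

\subsection{The lifted surface}
Let $X_\infty\to X$ be the infinite cyclic cover determined by $\phi=\phi_1+\dots+\phi_n$, with deck transformation $t$. Fix a lift $P_0$ of the junction $P$, and set $P_j=t^jP_0$. The $N$-fold cover $X_\infty/t^N$ consists of the junctions $P_j$ for $j\in\Z/N$, together with one connected piece for each $i$. This piece is the $N$-fold cyclic cover $X_{i,N}$ of $X_i$, with $N$ balls removed.

Let $\tS_N$ be the preimage of $\Sigma$ in $X_\infty/t^N$, and let $L_{i,j}\subset\del P_j$ be the lift of $L_i$. The links $L_{i,j}$ are the neck links of $\tS_N$.

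By a \emph{piece} of $\Sigma$ we mean a component of one of $\Sigma_0,\Sigma_1,\dots,\Sigma_n$. For a piece $Q$, let $e(Q)\geq0$ be the generator of $\phi(H_1(Q;\Z))\subset\Z$.

\begin{lemma}\label{lem:wind}
For each $i$ with $1\leq i\leq m$, the skein $\Sigma_i$ has a component $Q$ with $e(Q)\neq0$.
\end{lemma}

\begin{proof}
Any $\psi\in H^1(X_i;\Z)$ comes from a class in $H^1(X_i^\circ,\del X_i^\circ;\Z)$, and then
$$\langle\phi_i\cup\psi,\alpha_i\rangle=\bigl\langle\phi_i|_{\Sigma_i}\cup\psi|_{\Sigma_i},[\Sigma_i,\del\Sigma_i]\bigr\rangle.$$
If $e(Q)=0$ for all components $Q$ of $\Sigma_i$, then $\phi_i|_{\Sigma_i}=0$, and $\alpha_i$ does not wind.
\end{proof}

\begin{lemma}\label{lem:rank}
Suppose that $m\geq1$. There is a constant $C_0$ such that, for every $N$:
\begin{enumerate}[(a)]
\item The surface $\tS_N$ has at most $C_0$ components;
\item The neck links span a subspace of dimension at least $(m-1)N-C_0$ in $H_1(\tS_N;\Q)$.
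\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wind}, the subgroup $\phi(H_1(\Sigma;\Z))$ has finite index in $\Z$. This index bounds the number of components of $\tS_N$, which proves (a).

For (b), we work over $\C$ and bound the dimension of the space of relations
\begin{equation}\label{eq:rel}
\sum_{i=1}^{m-1}\ \sum_{j\in\Z/N}c_{i,j}\,[L_{i,j}]=0\in H_1(\tS_N;\C).
\end{equation}
This space is invariant under $t$. Thus, it is a direct sum of eigenspaces, one for each $N$th root of unity $\zeta$, consisting of the relations with $c_{i,j}=\zeta^jc_i$. Each eigenspace has dimension at most $m-1$. It suffices to show that the eigenspace is zero unless $\zeta$ belongs to a finite set that does not depend on $N$.

For each piece $Q$, choose a component $\widetilde Q$ of its preimage in $X_\infty$, taking $\widetilde Q\subset P_0$ when $Q\subset P$. For each component $\lambda$ of $L_i$, let $Q'(\lambda)\subset\Sigma_0$ and $Q''(\lambda)\subset\Sigma_i$ be the two adjacent pieces. Choose $a(\lambda)\in\Z$ such that the lift of $\lambda$ to $\del P_0$ lies on $t^{a(\lambda)}\widetilde{Q''(\lambda)}$.

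Consider a relation \eqref{eq:rel} with $c_{i,j}=\zeta^jc_i$, and set $c_i=0$ for $i\geq m$. Its left-hand side is the boundary of a linear combination of the lifted pieces. After projecting this combination to the corresponding eigenspace, we can assume that the image of $t^j\widetilde Q$ in $\tS_N$ has coefficient $\zeta^jf_Q$, for some numbers $f_Q$. Since $t^{e(Q)}$ preserves $\widetilde Q$, we have $(\zeta^{e(Q)}-1)f_Q=0$. Let us exclude the finitely many $\zeta$ such that $\zeta^{e(Q)}=1$ for some $Q$ with $e(Q)\neq0$. We then have
\begin{equation}\label{eq:system}
\begin{aligned}
f_Q&=0&&\text{for every piece $Q$ with }e(Q)\neq0,\\
\zeta^{a(\lambda)}f_{Q''(\lambda)}-f_{Q'(\lambda)}&=c_i&&\text{for every $i$ and every component $\lambda$ of }L_i.
\end{aligned}
\end{equation}
This is a linear system in the unknowns $f_Q$ and $c_1,\dots,c_{m-1}$. Its coefficients are Laurent polynomials in $\zeta$, independent of $N$.

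We claim that the system \eqref{eq:system}, evaluated at $\zeta=1$, has only the zero solution. Given a solution, set $f'_Q=f_Q$ for $Q\subset\Sigma_0$, and $f'_Q=f_Q-c_i$ for $Q\subset\Sigma_i$ with $i\geq1$. The second line of \eqref{eq:system} says that $f'$ takes the same value on adjacent pieces. Since $\Sigma$ is connected, $f'$ is constant. By Lemma~\ref{lem:wind}, for each $i\leq m$ there is a piece in $\Sigma_i$ with $f_Q=0$, so this constant equals $-c_i$. Taking $i=m$ shows that the constant is zero. Hence all $c_i$ vanish, and so do all $f_Q$.

It follows that some maximal minor of the system is a non-zero Laurent polynomial. If $\zeta$ is not one of its roots, and was not excluded above, then the eigenspace is zero.
\end{proof}

\subsection{Moving the skeins}
We would like to place all the lifted skeins in one symplectic manifold, while changing them as little as possible.

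\begin{definition}\label{def:reemb}
A \emph{re-embedding} of $\tS_N$ of cost at most $C$ consists of a manifold $M$ as in Proposition~\ref{prop:necks}, and a closed surface $\hS\subset M$ transverse to the necks, such that:
\begin{enumerate}[(a)]
\item There is a compact surface $\Sigma^\circ$, with at most $C$ boundary circles, that is a subsurface of both $\tS_N$ and $\hS$. Its interior contains all the neck links of both surfaces, and the two collections of neck links coincide;
\item The complement $\hS\setminus\Sigma^\circ$ has at most $C$ components;
\item We have $\hS\cdot\hS>0$ and $\delta(\hS)\leq N\delta(\Sigma)+C$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:limit}
Suppose there is a constant $C$ such that $\tS_N$ has a re-embedding of cost at most $C$ for all large $N$. Then
$$2g(\Sigma)\ \geq\ 2m+\sum_{i=1}^n\bigl(\alpha_i\cdot\alpha_i+K_{X_i}\cdot\alpha_i\bigr).$$
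\end{proposition}

\begin{proof}
The inequality says that $\delta(\Sigma)\geq2m-2$. Let $c$ and $k$ be as in Proposition~\ref{prop:necks}, for the surface $\hS$. Let $\tilde c$ and $\tilde k$ be the corresponding numbers for $\tS_N$.

Each component of $\Sigma^\circ$ either has a boundary circle or is a component of $\tS_N$. Thus, $\Sigma^\circ$ has at most $\tilde c+C$ components, and $c\leq\tilde c+2C$.

The span of the neck links in $H_1(\Sigma^\circ;\Q)$ has dimension at least $\tilde k$. The kernel of $H_1(\Sigma^\circ;\Q)\to H_1(\hS;\Q)$ is a quotient of $H_2(\hS,\Sigma^\circ;\Q)$, which has dimension at most $C$. Thus, $k\geq\tilde k-C$.

Proposition~\ref{prop:necks} now gives
$$N\delta(\Sigma)\ \geq\ 2\tilde k-2\tilde c-7C.$$
If $m\geq1$, then $\tilde k-\tilde c\geq(m-1)N-2C_0$ by Lemma~\ref{lem:rank}. If $m=0$, then $\tilde k-\tilde c\geq-N$, because $\tS_N$ has at most $N$ components. In both cases, the result follows by dividing by $N$ and letting $N\to\infty$.
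\end{proof}

\section{Admissible manifolds}\label{sec:adm}
In this section we construct re-embeddings using the surfaces $F_i$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with some reductions. Dividing $\phi_i$ by an integer, we can assume it is primitive. Changing the signs of the symplectic forms, we can assume that $K_{X_i}\cdot\alpha_i\geq0$. Blowing up small balls centered on $F_i$ and disjoint from $\Sigma$, we can assume that $F_i\cdot F_i=0$. None of this changes the inequality to be proved. We take the connected sum away from the surfaces $F_i$. By Proposition~\ref{prop:limit}, it suffices to find re-embeddings of bounded cost.

We first put the skeins in a standard position. A neighborhood $F_i\times D^2$ of $F_i$ is attached to its complement using one $2$-handle, with core $\{x\}\times D^2$, followed by handles of higher index. As in \cite[Section 4]{MN}, after an isotopy $\Sigma_i$ meets this neighborhood only in disks parallel to the core:
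$$\Sigma_i\cap(F_i\times D^2)=\{x_{i,1},\dots,x_{i,k_i}\}\times D^2.$$
Let $k_i^+$ and $k_i^-$ be the numbers of positively and negatively oriented disks. The rest of the skein ends on the corresponding cable of the attaching circle. Since $\phi_i$ vanishes on $F_i$, the neighborhood has $N$ disjoint lifts to $X_{i,N}$. We choose one of them, and denote it by $F_i\times D^2$ again. The lifted skein meets it in the same $k_i$ disks, for every $N$.

Next, we build a manifold that contains new caps for these cables. For $1\leq i\leq n$, let $W_i=F_i\times T^2$, with a product symplectic form. Choose non-separating simple closed curves $u_i\subset F_i$ and $v\subset T^2$, with $u_i$ missing the points $x_{i,l}$, and choose a point $y\in T^2\setminus v$. The torus $u_i\times v$ is Lagrangian and non-zero in real homology. It is disjoint from $F_i\times\{y\}$ and from the tori $\{x_{i,l}\}\times T^2$. We perturb the form slightly, so that $u_i\times v$ becomes symplectic and these other surfaces remain symplectic.

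We use one more block, $W_0=T^2\times T^2$, in order to make the self-intersection positive. Choose a non-separating curve $u_0$ in the first factor. Take the union of $q\geq1$ tori of the form $T^2\times\{\mathrm{pt}\}$ and one torus of the form $\{\mathrm{pt}\}\times T^2$, all disjoint from $u_0\times v$. Smoothing the double points gives a connected symplectic surface $S_q$ with $S_q\cdot S_q=2q$, still disjoint from $u_0\times v$. We perturb the form so that $u_0\times v$ becomes symplectic and $S_q$ remains symplectic. The integer $q$ will be chosen below.

Let $Z$ be the following symplectic sum. Start with an elliptic K3 surface. Sum it along $n+1$ regular fibers with $W_0,\dots,W_n$, using the tori $u_i\times v$. Then, for each $i\geq1$, sum the result along $F_i\times\{y\}$ with $X_{i,N}$, using the chosen lift of $F_i$. We rescale each form as it is added, so that the areas match. The complement of the fibers in the K3 surface contains the complement of a nucleus, which has $b^+=2$. Therefore, $b^+(Z)>1$.

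The input balls of all the lifted skeins lie in $Z$. Remove them, and glue in the junctions $P_j$ in the same way as in $X_\infty/t^N$. This gives the manifold $M$. The surface $\tS_N$, with the $\sum_ik_i$ chosen disks removed, is a surface $\Sigma^\circ\subset M$. Each of its boundary circles bounds the punctured torus $\{x_{i,l}\}\times(T^2\setminus D^2)$ in $W_i$. Let $\hS$ be the union of $\Sigma^\circ$, these punctured tori with the appropriate orientations, and $S_q$. Conditions (a) and (b) in Definition~\ref{def:reemb} hold with a constant independent of $N$ and $q$.

It remains to compute the defect. Replacing a disk with a punctured torus increases $-\chi$ by $2$. It does not change the self-intersection, because both caps can be pushed off themselves by moving the point $x_{i,l}$. Along either cap, the ambient tangent bundle is, up to homotopy, the sum of a trivial complex line bundle and the tangent bundle of the cap. The two splittings agree along the boundary circle. Hence, for a positively oriented cap, the evaluation of $c_1$ changes by $\chi(T^2\setminus D^2)-\chi(D^2)=-2$. Thus, $K\cdot\hS$ increases by $2$ for each positive disk and decreases by $2$ for each negative disk. Since $\delta(S_q)=0$, we conclude that
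$$\delta(\hS)=N\delta(\Sigma)+4\sum_{i=1}^nk_i^-,\qquad\hS\cdot\hS=N\,\Sigma\cdot\Sigma+2q.$$
For each $N$, we choose $q$ large enough to make the second quantity positive. Then $\hS$ is a re-embedding whose cost is bounded independently of $N$.
\end{proof}

\begin{remark}
The error $4\sum k_i^-$ counts pairs of oppositely oriented strands in the cables. It depends on $\Sigma$, and cannot be bounded in terms of the class $[\Sigma]$. This is the reason for passing to covers.
\end{remark}

\section{Copies of a single manifold}\label{sec:self}
When the summands and the classes are all the same, the lifted skeins can be placed one after another in a longer cyclic cover.

\begin{proof}[Proof of Theorem~\ref{thm:self}]
We can assume that $\phi$ is primitive and that $K_X\cdot\alpha\geq0$. We apply Section~\ref{sec:covers} with $X_i=X$ and $\phi_i=\phi$, so that $m=n$. Again, it suffices to find re-embeddings of bounded cost.

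View $\Sigma_1,\dots,\Sigma_n$ as skeins in the same manifold $X$, all in the class $\alpha$. Let $Y\subset X$ be a connected hypersurface dual to $\phi$, disjoint from the input ball. We can assume that $\Sigma_i$ meets a collar $Y\times[-1,1]$ in a product $\Gamma_i\times[-1,1]$, for an oriented link $\Gamma_i\subset Y$. Each $\Gamma_i$ represents the class $\alpha\cap[Y]\in H_1(Y;\Z)$. Hence there is an embedded cobordism $R_i\subset Y\times[-1,1]$ from $\Gamma_i$ to $\Gamma_{i+1}$, where the indices are taken modulo $n$. We fix these cobordisms once and for all.

From each of the $n$ copies of the $N$-fold cover of $X$, remove one lift of the collar. Arrange the resulting segments in a cycle, with a copy of $Y\times[-1,1]$ between consecutive ones. The outcome is the $nN$-fold cyclic cover $Z$ of $X$. This is symplectic, with $b^+(Z)\geq b^+(X)>1$. The $i$th segment contains the lift of $\Sigma_i$, with one copy of $\Gamma_i\times[-1,1]$ removed. We join consecutive lifts using the cobordisms $R_i$. Gluing in the junctions as in the previous proof, we obtain a closed surface $\hS\subset M$. Conditions (a) and (b) in Definition~\ref{def:reemb} hold with a constant independent of $N$.

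To check (c), cap off $\Sigma_i$ inside its input ball. Along the resulting closed surface, choose generic sections of the normal bundle and of the canonical line bundle, with no zeros in the collar. They have $\alpha\cdot\alpha$ and $K_X\cdot\alpha$ zeros respectively, counted with signs. Lift these sections to the $i$th segment, and extend them over each $R_i$ in a way that does not depend on $N$. Counting zeros, we get
$$\hS\cdot\hS=nN\,\alpha\cdot\alpha+C_1,\qquad K\cdot\hS=nN\,K_X\cdot\alpha+C_2,$$
where $C_1$ and $C_2$ do not depend on $N$. Moreover, $\chi(\hS)=N\chi(\Sigma)+\sum_i\chi(R_i)$. Thus, $\delta(\hS)-N\delta(\Sigma)$ does not depend on $N$, and $\hS\cdot\hS>0$ for large $N$.
\end{proof}

\section{Smooth structures}\label{sec:exotic}
For a closed $4$-manifold $V$ with $b^+>0$, let $G(V)$ be the smallest integer $g$ such that $H_2(V;\Q)$ is spanned by connected surfaces of genus at most $g$ and non-negative self-intersection. This is finite, because the classes of positive square span $H_2(V;\Q)$. It is an invariant of the oriented diffeomorphism type of $V$.

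\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
The K3 surface contains two disjoint nuclei $\mathcal N$ and $\mathcal N'$, with regular fibers $T$ and $T'$ \cite{GM}. A nucleus is simply connected, and its boundary is a homology sphere. Its fiber has trivial normal bundle and meets an embedded sphere of square $-2$ in one point. In the Kummer construction, $T$ and $T'$ come from coordinate tori in $T^4$, and we can choose the symplectic form so that $T$ is an elliptic fiber and $T'$ is Lagrangian. Thus, there are two small perturbations $\omega_+$ and $\omega_-$ of this form, for which $T$ is symplectic and $T'$ is symplectic with either of its two orientations.

We form $X_0$ by summing along $T$ with $T^2\times\{y\}\subset T^2\times T^2$. This does not affect $\mathcal N'$. For $j\geq1$, let $X_0(j)$ be the result of knot surgery \cite{FS} on $T'\subset X_0$, using the torus knot $T_{2,2j+1}$. The surgery replaces $\mathcal N'$ with a simply connected manifold $\mathcal N'(j)$, having the same boundary and the same even intersection form. By \cite{Freedman, Boyer}, the identity on the boundary extends to a homeomorphism from $\mathcal N'(j)$ to $\mathcal N'$. Therefore, the manifolds
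$$V_j=X_0(j)\#X_1\#\cdots\#X_n$$
are all homeomorphic to $X_0\#X_1\#\cdots\#X_n$.

Since $T_{2,2j+1}$ is fibered of genus $j$, the knot surgery is a symplectic sum \cite{FS}. Starting from $\omega_+$ and $\omega_-$, we get two symplectic structures on $X_0(j)$, with canonical classes $K^+$ and $K^-$. On $\mathcal N'(j)$ these classes are dual to $2j[T']$ and $-2j[T']$. They agree on the complement of $\mathcal N'(j)$, where the two forms are deformation equivalent. As $\del\mathcal N'$ is a homology sphere, it follows that $K^+-K^-$ is dual to $4j[T']$.

Both structures are admissible. Indeed, we can take $F$ to be a torus parallel to $T^2\times\{y\}$. For $\phi$, we pull back a non-zero class from the second factor of $T^2\times T^2$. This vanishes on a neighborhood of $T^2\times\{y\}$, so it extends by zero over the rest of $X_0(j)$.

The class $[T']$ is non-zero in $H_2(V_j;\Q)$. Hence, any collection of surfaces spanning $H_2(V_j;\Q)$ contains a surface $\Sigma$ with $\Sigma\cdot T'\neq0$. Let $\alpha_0$ be the coordinate of $[\Sigma]$ in $X_0(j)$. Then $|K^\pm\cdot\alpha_0|\geq2j$ for at least one choice of sign. If $\Sigma$ is connected and $\Sigma\cdot\Sigma\geq0$, Theorem~\ref{thm:main} gives $g(\Sigma)\geq j$. We conclude that $G(V_j)\geq j$, so the manifolds $V_j$ represent infinitely many diffeomorphism types.
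\end{proof}

\end{document}
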